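# Non-reconstruction implies factor of IID on regular trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every reversible finite-state Markov chain indexed by a regular tree that has trivial tail is a factor of IID, except possibly when it lies exactly on the Kesten–Stigum bound. Hard constraints are allowed, so the theorem covers random colourings and the hard-core model. We also show that finitely dependent Markov fields on trees are finitary factors of IID, while on the product of a tree and $\mathbb Z$ there is a finitely dependent process that is not a factor of IID at all.

## 1. Introduction

A process on a transitive graph is a *factor of IID* (FIID) if it is a measurable, automorphism-equivariant function of independent uniform labels. We call it a *block factor* if its law can be obtained by a rule of bounded radius.

Spinka [22] proved that finitely dependent processes on amenable transitive graphs are finitary FIID. He asked whether they are finitary FIID, or at least FIID, on trees and other nonamenable graphs. On regular trees, Lyons [12] recorded as open both whether finite dependence implies FIID and whether the much weaker property of a trivial tail does. We treat the second question for Markov chains.

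Let $T$ be the $d$-regular tree, with $d\ge3$ and $b=d-1$. Let $P$ be a transition matrix on a finite set $S$, reversible for a positive probability vector $\pi$. The Markov chain $\mu$ gives a root $o$ a spin with law $\pi$ and applies $P$ independently along edges away from $o$. Let $\theta$ be the norm of $P$ on the mean-zero functions in $L^2(\pi)$.

The chain is *non-reconstructible* if the root is asymptotically independent of the spins at distance $n$. This is equivalent to having a trivial tail, and it forces $b\theta^2\le1$ [11].

**Theorem 1.** *If $\mu$ is non-reconstructible and $b\theta^2<1$, then $\mu$ is a factor of IID. If it is non-reconstructible and $b\theta^2=1$, it is a weak limit of factors of IID.*

**Previous results.** On $\mathbb Z$, every mixing Markov chain is Bernoulli [7]. On trees, mixing does not suffice [6], and no chain with $b\theta^2>1$ is FIID [2, 12].

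The classical constructions work in regimes of Gibbs uniqueness, or use monotonicity. Beyond them, Nam, Sly and Zhang [15] proved that the free Ising model is FIID for $\theta\le c/\sqrt b$ and large $d$, and conjectured this up to $1/\sqrt b$. (I understand that a solution of that conjecture was announced by OpenAI in 2026. I have not seen it and claim no priority for the Ising case.)

Galanis and Zhang [8] recently sampled colourings of $G(n,d/n)$ in polynomial time with $d/\log d$ colours. Their algorithm uses neighbourhoods of polynomial size and a global rejection step, so it is not a local rule. I know of no earlier general result deriving FIID from non-reconstruction.

Combining Theorem 1 with known bounds locates several FIID thresholds.

* **Colourings.** As $q\to\infty$, the uniform proper $q$-colouring is FIID for $b\le q(\log q+\log\log q+1-\log2-o(1))$, by [20]. It is not FIID for $b\ge(1+\varepsilon)q\log q$, by [17].
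* **Hard-core model.** As $d\to\infty$, it is FIID for fugacity below $(\log2-o(1))\log^2d/(2\log\log d)$, by [3]. This reaches density $(\log d+(1-o(1))\log\log d)/d$. No FIID independent set has density above $(1+o(1))\log d/d$ [17].
* **Ising and Potts models.** The free Ising model for all $d$, and the free three-state Potts model for large $d$, are FIID if $b\theta^2<1$, by [4, 21]. They are not FIID if $b\theta^2>1$.

In the first two cases $b\theta^2\to0$, so the spectral hypothesis holds.

Our other two theorems concern Spinka's question directly.

**Theorem 2.** *On $T\times\mathbb Z$ there is a finite-valued, automorphism-invariant, finitely dependent process that is not a factor of IID.*

**Theorem 3.** *Every finite-valued, invariant, finitely dependent Markov field of finite range on $T$ is a finitary factor of IID.*

Theorem 2 answers the question negatively for general nonamenable graphs. I do not settle it for non-Markov processes on the tree itself. Nor do I prove FIID in the case $b\theta^2=1$.

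**Method.** We run block Glauber dynamics from a block factor. The dynamics is used only to prescribe a sequence of *laws*. We realise these laws with few changes of spins, at a speed bounded by the square root of the free-energy dissipation. The main estimate (Proposition 5) bounds the free energy in terms of its dissipation. As a result, each spin changes finitely often, and the limit is an exact sample.

The entropy is Bowen's $f$-invariant [5]. Free-energy descent goes back to Holley [9], and to Shriver [19] on trees. The sequential coupling is in the style of Marton [13]. Lemma 1 has precedents in [10, 14], and Lemma 4 is a known consequence of the edge–vertex entropy inequality (see [6, 18]).

## 2. Notation and messages

Until Section 7, assume that $\mu$ is non-reconstructible and $b\theta^2<1$. Put $Q(a,a')=\pi(a)P(a,a')$. A pair is *allowed* if $Q>0$ on it, and *forbidden* otherwise. A configuration is *valid* if all its edges carry allowed pairs.

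Let $e=(v,u)$ be a directed edge, with *tail* $v$ and reverse $\bar e$. Write $T(e)$ for the component of $u$ in $T-e$, and $L_j(e)$ for its vertices at distance $j$ from $v$. Put
$$T_j(e)=L_1(e)\cup\dots\cup L_j(e),\qquad W_j(e)=T_j(e)\cup T_j(\bar e).$$
With $B_j$ denoting balls,
$$W_j=B_j(u)\cap B_j(v),\qquad W_{j+1}=B_j(u)\cup B_j(v)=B_j(v)\cup L_{j+1}(e).$$
The set $\bar\Lambda$ consists of $\Lambda$ and its neighbours. By considering the tail nearer to a common vertex, we get the following fact.

(★) If $e\ne e'$ and $T_j(e)$ meets $T_j(e')$, then the tail of one edge lies in the set $T_{2j}$ of the other.

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the $L^2$ norm of a random vector.

By [1, Theorem 1.1 and §4], a square-integrable FIID process $\xi$ on directed edges has correlation at most $C(k+1)b^{-k/2}$ in absolute value between edges at distance $k$. For $w\in T(e)$, let $e_w=(w^-,w)$ be the edge entering $w$ from the direction of $v$. Summing covariances gives
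$$\Big\|\sum_{w\in L_i(e)}\xi_{e_w}\Big\|\le Ci\,b^{i/2}\|\xi_e\|+b^i|\mathbb E\xi_e|.\tag{1}$$

In the rooted $b$-ary tree, the *message* of depth $n$ at $u$ is
$$M_n(a)=\mu(X_u=a\mid\text{spins }n\text{ generations below }u)/\pi(a).$$
Its *size* is $[M]=\sqrt{\min\pi}\,\|M-1\|_\pi\in[0,1]$.

**Lemma 1.**

(a) $\mathbb E_\mu[M_n]^2\le C\alpha^n$ for some $\alpha<1$.

(b) For each $\varepsilon>0$ and all large $n$, $\mu([M_n]>\varepsilon)\le\exp(-e^{cn})$.

(c) For each $\varepsilon>0$ there are $r$ and $\varepsilon'>0$ with the following property. If $n\ge r$ and $[M_n]>\varepsilon$, then two distinct vertices $r$ generations below $u$ have depth-$(n-r)$ messages of size greater than $\varepsilon'$.

*Proof.* In terms of the children's messages, $M=Z^{-1}\prod_iPM^i$, where $Z=\pi(\prod_iPM^i)$. Here $Z$ is the density of the joint law of the $b$ boundary configurations with respect to the product of their marginals. Write $\mathbb E_\otimes$ for expectation under that product, and put $x_n=\mathbb E_\mu\|M_n-1\|_\pi^2$. Then
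$$x_{n+1}=\mathbb E_\otimes Z^2\|M-1\|_\pi^2+\mathbb E_\otimes Z(1-Z)\|M-1\|_\pi^2 .$$
The first term is at most $\mathbb E_\otimes\|\prod_iPM^i-1\|_\pi^2\le b\theta^2x_n+Cx_n^2$. The second is at most $Cx_n^{3/2}$, because $[M]\le C\sum_i[M^i]$ and $|1-Z|\le C\sum_{i\ne j}[M^i][M^j]$. Since $x_n\to0$, (a) follows.

Now let $M^1,M^2,\dots$ be the messages four generations below $u$, in decreasing order of size. If all but the first equal $1$, then $M=P^4M^1$ and the normalising constant is $1$. Since $\theta^4\le1/4$, we obtain
$$[M]\le\tfrac14[M^1]+C[M^2].$$
This is a Lipschitz estimate when $[M^2]$ is small, and is trivial otherwise.

Choose $t\ge1$ with $C2^{-t}\le1/4$, and put $\Sigma=\sum_i[M^i]^{1/t}$. Then $[M^1]\le\Sigma^t$ and $[M^2]\le(\Sigma/2)^t$, so $[M]\le\Sigma^t/2$. Iterating,
$$(2^j[M])^{1/t}\le\sum_w[M^w]^{1/t},$$
where $w$ runs over generation $4j$. This gives (c): take $(2^j\varepsilon)^{1/t}\ge2$ and $b^{4j}(\varepsilon')^{1/t}\le1$.

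For (b), take $j=\lfloor c'n\rfloor$ with $c'$ small. Given the spins in generation $4j$, the summands are independent and lie in $[0,1]$. By (a), their total mean is at most $1$ for large $n$. Hence the exponential of the sum has mean at most $e^2$, and Markov's inequality gives (b). ∎

All constants and thresholds below depend on the chain only through $d$, $S$, the set of allowed pairs, a lower bound for the nonzero entries of $Q$, and the constants in Lemma 1(a). Since $\theta<1/\sqrt2$, some power $P^{i_0}$ is positive. The nonzero entries of all powers of $P$ are therefore bounded below.

Call a configuration on a generation of the $b$-ary tree *flexible* if it has a valid extension with any prescribed root spin. A sufficiently small message implies flexibility. So generation $r$ fails to be flexible with $\mu$-probability at most $\exp(-e^{cr})$, for large $r$.

## 3. Entropy on the tree

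A *process* is an invariant family of finite-valued variables $X_v$. The value set may depend on $v$; for instance, $X_v$ may be a pattern on a ball around $v$. *Marks* are finite-valued IID labels on vertices or directed edges, independent of $X$. *Local* means equivariant and determined by a bounded neighbourhood. Define
$$F_r(X)=H(X_{B_r})-\tfrac d2H(X_{W_r}),\qquad f(X)=\lim_rF_r(X).$$
For an $S$-valued process, let $\rho$ be the law of $(X_v,X_u)$ on an edge, and put
$$F(\rho)=\tfrac d2H(X_v,X_u)-bH(X_v),\qquad N(X)=F(\rho)-f(X).$$

**Lemma 2.** The sequence $F_r$ is nonincreasing, and $N\ge0$. Moreover:

(a) Let $Z_v$ and $Z_e$, indexed by vertices and undirected edges, be local functions of $X$ and marks. Suppose $Z_v$ determines $X_v$, and determines $Z_e$ for each edge $e$ at $v$. Then $f(X)\le H(Z_v)-\frac d2H(Z_e)$.

(b) Processes that are local functions of each other have the same $f$.

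(c) $f(X,Y)\le f(X)+H(Y_o\mid X)$. Equality holds if, given $X$, the $Y_v$ are independent with laws that are local functions of $X$.

(d) If $X'$ is a local function of $X$ and marks, then $f(X')\ge f(X)-H(X_o\mid X'_o)$.

(e) If $N\to0$ and $\rho\to Q$ along a sequence of processes, their laws converge to $\mu$.

*Proof.* First prove (a) without marks. Put $a_r=H(Z_v,X_{B_r})$ and $c_r=H(Z_e,X_{W_r})$. Let $\xi$ be the spins on $L_{r+1}(e)$. Subadditivity and symmetry give
$$a_{r+1}-a_r\le dH(\xi\mid Z_e,X_{B_r(v)})\le\tfrac d2(c_{r+1}-c_r).$$
Thus $a_r-\frac d2c_r$ is nonincreasing, and it equals $F_r$ for large $r$. This proves the inequality. Taking $Z_v=X_v$ and $Z_e$ constant shows that $F_r$ is nonincreasing. Also $F_1\le F(\rho)$, so $N\ge0$.

For (b), use the patterns of the other process on large sets $B_r$ and $W_r$ as $Z_v$ and $Z_e$. For the inequality in (c), use $Z_v=(X_{B_r},Y_v)$ and $Z_e=X_{W_r}$. For equality, use (b) to assume that the law of $Y_v$ depends only on $X_v$, and note that $|B_r|-\frac d2|W_r|=1$.

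In particular, $f(X,U)=f(X)+H(U_o)$ for marks $U$, where edge marks are grouped by tail. Applying the mark-free case to $(X,U)$, with vertex variable $(Z_v,U_v)$, gives (a) in general. Part (d) follows from (b) and (c).

In (e), any limit has $F_r=F(Q)$ for all $r\ge1$. Equality in the steps above says that the $d$ sets $L_{r+1}$ around $v$ are independent given $B_r(v)$, for $r\ge0$. It also says that the two such sets at an edge are independent given $W_r$, for $r\ge1$. These properties determine the law from $Q$, and $\mu$ has them. ∎

For $e=(v,u)$ and $j\ge1$, define two σ-algebras:

* $\mathcal G_j(e)$ is generated by all spins outside $T_j(e)$.
* $\mathcal O_j(e)$ is generated by $X_v$ and the spins in $T(e)\setminus T_j(e)$.

The next lemma bounds $f$ from below.

**Lemma 3.** If $X$ is finitely dependent, then $f(X)\ge0$, and for every $k\ge1$,
$$N(X)\le\frac d2\Big(I(X_u;\mathcal G_k\mid X_v)+\sum_{j=1}^{k-1}I(X_u;\mathcal G_j\mid\mathcal O_j)\Big).\tag{2}$$

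*Proof.* The function $H^*(\Lambda)=H(X_\Lambda\mid X_{\Lambda^c})$ is supermodular. Put $V_j=H^*(B_j(v))$, $E_j=H^*(W_j)$ and $G_j=V_j-\frac d2E_j$. Supermodularity gives
$$V_{j+1}\ge dE_{j+1}-bV_j,\qquad E_{j+1}+E_j\ge2V_j.$$
Hence $G_{j+1}\ge G_j\ge G_0\ge0$.

For large $j$, the annuli $B_r\setminus B_j$ and $W_r\setminus W_j$ consist of $d$ and $2$ independent copies of the same piece. Therefore
$$F_r=H(X_{B_j}\mid X_{B_r\setminus B_j})-\tfrac d2H(X_{W_j}\mid X_{W_r\setminus W_j}).$$
Letting $r\to\infty$ gives $f=G_j$ for large $j$. So $f\ge G_k$ for all $k$.

Define $V'_j,E'_j,G'_j$ in the same way, with $v$ deleted from each set. Put $a_j=H(X_u\mid\mathcal G_j)$ and $\bar a_j=H(X_u\mid\mathcal O_j)$. Again $V'_{j+1}\ge dE'_{j+1}-bV'_j$, and in particular $G'_1\ge\frac d2a_1$. For $j\ge1$,
$$E'_{j+1}+E'_j\ge V'_j+H^*(B_j(u)\setminus v).$$
The chain rule gives
$$H^*(B_j(u)\setminus v)-V'_j=H(X_u\mid X_v,X_{B_j(u)^c})-H(X_v\mid X_u,X_{B_j(u)^c})\ge a_{j+1}-\bar a_j .$$
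Thus $G'_{j+1}\ge G'_j+\frac d2(a_{j+1}-\bar a_j)$, and so
$$G'_k\ge\tfrac d2\Big(a_k-\sum_{j<k}(\bar a_j-a_j)\Big).$$
Finally, since $W_k\subset B_k(v)$,
$$G_k-G'_k=H(X_v\mid X_{B_k^c})-\tfrac d2H(X_v\mid X_{W_k^c})\ge-(\tfrac d2-1)H(X_v).$$
As $F(\rho)=\frac d2H(X_u\mid X_v)-(\frac d2-1)H(X_v)$, we obtain (2). ∎

**Lemma 4.** Let $R$ be an FIID vertex set of density $0<h\le1/2$, with degrees measured in the induced subgraph. Then
$$\mathbb E[\deg_R(o)-2;\ o\in R]\le Ch/\log(1/h).$$
Consequently, if $h_1$ and $h_3$ are the densities of its vertices of degree at most $1$ and at least $3$, then
$$h_3\le2h_1+Ch/\log(1/h).\tag{3}$$

*Proof.* Lemma 3 gives $F\ge0$ for block factors, and hence for all FIID processes by approximation. Let $p$ be the probability that both ends of an edge lie in $R$. For the indicator of $R$, the edge entropy is at most $(2h-p)\log(1/h)+Ch$, and the vertex entropy is at least $h\log(1/h)$. Thus $0\le(h-dp/2)\log(1/h)+Ch$. ∎

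## 4. The main estimate

For an $S$-valued process, let $\Delta=|\rho-Q|$, and let $\tau$ be the probability that an edge is forbidden. Set
$$\phi(a,a')=\tfrac b2\log(\pi(a)\pi(a'))-\tfrac d2\log Q(a,a')$$
on allowed pairs, and $\phi=0$ otherwise. For a large constant $A$, fixed below, define the *free energy*
$$\mathcal L(X)=\langle\phi,\rho\rangle+A\Delta^2-f(X).$$
Expanding the entropies gives $\langle\phi,\rho\rangle-F(\rho)=O(\Delta^2+\sqrt\tau)$. So for large $A$,
$$N+\Delta^2-C\sqrt\tau\le\mathcal L\le N+2A\Delta^2+C\sqrt\tau.\tag{4}$$

Put $\omega=\frac{4A}d(\rho-Q)$. For finite $\Lambda$, let $\gamma_\Lambda$ be the law on valid fillings of $\Lambda$, given its boundary spins, with weights
$$\exp\Big(-\sum_{e\text{ meeting }\Lambda}\big(\tfrac2d\phi+\omega\big)(x_e)\Big).$$
For $\omega=0$ this is the conditional law under $\mu$. If no valid filling exists, let $\gamma_\Lambda$ be uniform.

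Given a small $s>0$, put
$$n=\lceil\log^{1/3}(1/s)\rceil,\qquad B=B_{2n}(o),$$
so that $|B|=s^{-o(1)}$. Let $\mathsf V$ be the event that $X$ is valid on $\bar B$. With $D$ denoting relative entropy, the *dissipation* is
$$\mathcal I(X)=\mathbb E\big[D\big(\mathrm{Law}(X_B\mid X_{B^c},\mathsf V)\,\big\|\,\gamma_B\big);\ \mathsf V\big].$$

**Proposition 5.** There are $A$ and $s_0>0$ such that the following holds for $s\le s_0$. If $X$ is a block factor with $\mathcal L\le2s$, $\tau\le s^4$ and $\mathcal I\le s^{3/2}$, then $\mathcal L\le s/2$.

In the rest of this section $X$ satisfies these hypotheses, and
$$\sigma=s/\log^3(1/s).$$
Constants $C$ do not depend on $A$; only the required smallness of $s$ does.

By (4), $N+\Delta^2\le3s$. Hence $|B||\omega|\to0$ as $s\to0$. For every $\Lambda$ inside a ball of radius $2n$, it follows that $\gamma_\Lambda$ is within a factor $1+o(1)$ of the conditional law under $\mu$. For such $\Lambda$, the chain rule and Pinsker's inequality also give
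$$\mathbb E\,d_{\rm TV}\big(\mathrm{Law}(X_\Lambda\mid X_{\Lambda^c}),\gamma_\Lambda\big)^2\le C(\mathcal I+|B|\tau)=o(\sigma).\tag{5}$$

### 4.1 Influential boundaries are rare

**Lemma 6.** Fix $m$ and $\varepsilon>0$. If $s$ is small, then for every σ-algebra $\mathcal H\subset\mathcal G_n(e)$ for which $X_v$ is measurable,
$$\mathbb P\Big(d_{\rm TV}\big(\mathrm{Law}(X_{T_m(e)}\mid\mathcal H),\ \mu(\,\cdot\mid X_v)\big)>\varepsilon\Big)\le\sigma.$$

*Proof.* By convexity and Markov's inequality, it suffices to obtain the bound $o(\sigma)$ for $\mathcal H=\mathcal G_n$ and every $\varepsilon$. By (5), we may replace the conditional law by $\mu(\cdot\mid X_v,X_{L_{n+1}})$. We may also assume that $X$ is valid on $B_{2n}(v)$.

On $T_m$, this law is $\mu(\cdot\mid X_v)$ reweighted by the messages at $L_m$. If it is far from $\mu(\cdot\mid X_v)$, one of those messages has size bounded below. By Lemma 1(c), two vertices of $L_{m+r}$ below it then have messages of size greater than some fixed $\varepsilon'$.

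Call an edge $e'$ *bad* if $X$ is valid on $\overline{T_n(e')}$ and some vertex of $T_r(e')$ has a message of depth $n+1-m-r$ and size greater than $\varepsilon'$. The last common ancestor of our two vertices is the tail of two bad edges. Let $R_0$ be the set of vertices that are tails of at least two bad edges, and let $z$ be its density. It suffices to prove $z=o(\sigma)$.

Let $\mu_\rho$ be the Markov chain with edge law $\rho$. On valid patterns on $\overline{T_n}$ it is within a factor $2$ of $\mu$. By Lemma 1(b),
$$\beta:=\mu_\rho(e'\text{ is bad})\le\exp(-e^{cn}).$$

*Step 1: disjoint bad subtrees are expensive.* Consider a family of bad edges, chosen locally from $X$ and marks, whose sets $T_n$ are disjoint. Let $y$ be its density, meaning the expected number of members with tail $o$. We claim that
$$y<y_0:=se^{-cn/2}.\tag{6}$$
If not, thin the family independently so that $y=y_0$.

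Partition $T$ into *cells*: these sets $T_n$, and singletons. Let $Z_v$ record the cell $\Lambda$ containing $v$ and the pattern $X_{\bar\Lambda}$. For an edge inside a cell, let $Z_e$ record the same data. For any other edge, let it record the two spins.

Define three sub-probability laws:

* $\nu_1$ is the law of $X_{B_1(o)}$ on the event that $\{o\}$ is a cell.
* $\nu_2$ is the law of $X_{\overline{T_n(e)}}$ on the event that $e$ is in the family.
* $\nu_3$ is the law of the spins on an edge, on the event that it lies inside no cell.

With $h=y|T_n|$, their masses are $1-h$, $y/d$ and $1-2(h-y)/d$. Each cell has one more vertex than it has edges. So Lemma 2(a) and mass transport give
$$f(X)\le H(\nu_1)+dH(\nu_2)-\tfrac d2H(\nu_3).$$

Write $H(\nu_i)=-\sum\nu_i\log\mu_\rho-\sum\nu_i\log(\nu_i/\mu_\rho)$. The first sums contribute exactly $F(\rho)$ in total, because for each cell
$$\log\mu_\rho(x_{\bar\Lambda})=\sum_{v\in\Lambda}\log\mu_\rho(x_{B_1(v)})-\sum_{e\subset\Lambda}\log\rho(x_e).$$
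By the log-sum inequality, the second sums for $\nu_1$ and $\nu_2$ contribute at most $h$ and $y\log(d\beta/y)$. For $\nu_3$, use $\log x\le x-1$. The measure $\rho-\nu_3$ lives on allowed pairs, where $\rho$ is bounded below, so this contribution is at most $-(h-y)+Ch^2$. Therefore
$$y\log\frac{y}{d\beta}-y\le N+Ch^2\le4s.$$
Since $\log(1/y_0)=O(n^3)$, the left side is at least $\frac12se^{cn/2}$. This contradiction proves (6).

*Step 2: finding disjoint subtrees.* Suppose a local family of bad edges has density $y'$, and each of its sets $T_n$ meets on average at most $k\ge1$ others. Keep each member with probability $1/(2k)$, and discard those whose set meets that of another kept member. The result is a disjoint family, so (6) gives
$$y'\le4ky_0.\tag{7}$$
The trivial bound $k\le Cb^{2n}$ already shows that $z\le\sqrt s$.

Call a bad edge $e'$ *thin* if its tail is in $R_0$ and $|R_0\cap T_{4n}(e')|\le4n$. Let $z'$ be the density of thin edges. Let $R$ consist of $R_0$ and all paths of length at most $4n$ between its points. Use $h,h_1,h_3$ for $R$ as in Lemma 4. Then $h\le s^{1/3}$.

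Consider a point of $R_0$ that is not the tail of a thin edge. In each of two directions it sees two points of $R_0$ on a common level, within distance $4n$. It therefore has degree at least $2$ in $R$, and it is joined within $R$ to a vertex of degree at least $3$ by a path of length at most $4n$. Counting along paths of degree-two vertices gives
$$h_1\le z',\qquad z\le z'+Cnh_3,\qquad h\le Cn(z+h_3).$$
Since $n^2=o(\log(1/h))$, inequality (3) yields $h_3\le Cz'$. Hence $z\le Cnz'$.

Finally, fix a vertex $x$ and $i\le2n$, and consider the thin edges $e'$ with $x\in L_i(e')$. Their tails are distinct, and each tail lies in the set $T_{4n}$ of every other such edge. So there are at most $4n+1$ of them. By (★) and mass transport, (7) applies to the thin edges with $k=Cn^2$. Thus $z\le Cn^3y_0=o(\sigma)$. ∎

### 4.2 A contraction

Put $p_j(e)=\mathrm{Law}(X_u\mid\mathcal G_j(e))$ and $\bar p_j(e)=\mathrm{Law}(X_u\mid\mathcal O_j(e))$.

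**Lemma 7.** There are $\ell$, $\varepsilon_0>0$ and $C$ such that the following holds for small $s$. For $j\ge n$, let $K_j(e)$ be a stochastic matrix that is an equivariant function of the spins in $T(e)\setminus T_j(e)$. Assume that it vanishes on forbidden pairs and is entrywise within $\varepsilon_0$ of $P$. Put
$$\delta_j(e)=p_j(e)-K_j(e)(X_v,\cdot),$$
and suppose that $|\mathbb E[\delta_j(e);X_v=a]|\le\eta$ for all $a$ and $j$.

Then for each $j\ge2n$ there is an $\mathcal O_j$-measurable vector $\kappa$ with
$$\|p_j-\kappa\|\le\tfrac14\max_{0\le i<\ell}\|\delta_{j-i}\|+C(\eta+\sqrt\sigma).$$
If all $K_j$ equal $P$, then $\kappa$ is a function of $X_v$.

*Proof.* All error terms are in $L^2$. Write $\mathcal G=\mathcal G_j(e)$ and fix $y\in S$. Let $g(X_v,X_{L_\ell})$ be the probability of $X_u=y$ under $\gamma_{T_{\ell-1}}$, and let $g^\mu$ be the corresponding probability under $\mu$. By (5),
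$$p_j(y)=\mathbb E[g\mid\mathcal G]+O(\sqrt\sigma).$$

For $w\in L_i(e)$ with $i\le\ell$, write $K_w=K_{j+1-i}(e_w)$ and $\delta_w=\delta_{j+1-i}(e_w)$. All the $K_w$ are $\mathcal O_j(e)$-measurable.

List $T_\ell$ level by level. Let $g_w(X_{<w},X_w)$ be the mean of $g$ when the spins after $w$ are drawn using these matrices. Let $\kappa(y)$ be its mean when all spins of $T_\ell$ are so drawn. Telescoping,
$$g-\kappa(y)=\sum_{w\in T_\ell}\Big(g_w(X_{<w},X_w)-\sum_aK_w(X_{w^-},a)\,g_w(X_{<w},a)\Big).$$

Take a fixed $m>\ell$, and put $\Lambda_w=T_m(e)\setminus(T(e_w)\cup\{w^-\})$. Let $\hat g_w(a)$ be the average of $g_w(\cdot,a)$ under $\gamma_{\Lambda_w}$. Apply (5) to $\Lambda_w$ in the term indexed by $w$. The vector $\hat g_w$ is measurable for $\mathcal G_{j+1-i}(e_w)$, which contains $\mathcal G$. Hence
$$p_j(y)-\kappa(y)=\sum_{w\in T_\ell}\mathbb E[\langle\hat g_w,\delta_w\rangle\mid\mathcal G]+O(\sqrt\sigma).\tag{8}$$
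At a cost of $O(\sqrt\tau)$, restrict each inner product to spins $a$ allowed next to $X_{w^-}$.

We now replace $\hat g_w(a)$ by
$$\bar g_w(a)=\mathbb E_\mu[g^\mu\mid X_v,X_{w^-},X_w=a],$$
taken to be $0$ when undefined. On valid configurations, replacing the matrices $K$ by $P$ and $\gamma$ by $\mu$ changes $\hat g_w$ by at most $C_\ell\varepsilon_0+o(1)$. The resulting function is a $\mu$-average given $X_v$, $X_{w^-}$ and part of $L_{m+1}$. As $m\to\infty$, it tends to $\bar g_w$ in $L^2(\mu)$ by Lemma 1(a). Thus
$$|\hat g_w-\bar g_w|\le C_\ell\varepsilon_0+o(1)+r_w(X_v,X_{T_{m+1}}),$$
where $r_w$ is bounded and $\mathbb E_\mu r_w^2\to0$ as $m\to\infty$.

Given $\varepsilon_1>0$, choose $\varepsilon_0$ small and $m$ large. Lemma 6 then gives $\mathbb E[|\hat g_w-\bar g_w|^2\mid\mathcal G]\le\varepsilon_1^2$ outside an event of probability $\sigma$. By conditional Cauchy–Schwarz, the replacement costs at most $\varepsilon_1\|\delta_w\|+C\sqrt\sigma$ in each term of (8).

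The coordinates of $\delta_w$ sum to zero. So, at a further cost of $O(\sqrt\tau)$, we can replace $\bar g_w$ by
$$c_i(X_v,X_{w^-},a)=\bar g_w(a)-\mathbb E_\mu[g^\mu\mid X_v,X_{w^-}].$$
This function depends on $w$ only through its level $i$. Under $\mu$, the variable $c_i(X_v,X_{w^-},X_w)$ is a conditional expectation of the martingale difference of $g^\mu$ at $w$. Therefore
$$b^{i-1}\,\mathbb E_\mu c_i^2\le\mathbb E_\mu\mathrm{Var}_\mu(g^\mu\mid X_v)\le C\alpha^\ell.$$
The nonzero probabilities of triples $(X_v,X_{w^-},X_w)$ are bounded below, uniformly in $i$. Hence $|c_i|\le C\alpha^{\ell/2}b^{-i/2}$.

Apply (1) to the processes $\mathbf 1\{X_{w^-}=a'\}\,\delta_w(a)$, and sum over $a'$, $a$ and $i$. The result is
$$\|p_j-\kappa\|\le C\big(\ell^2\alpha^{\ell/2}+|T_\ell|\varepsilon_1\big)\max_{0\le i<\ell}\|\delta_{j-i}\|+C_\ell(\eta+\sqrt\sigma).$$
Choose $\ell$ large and then $\varepsilon_1$ small. ∎

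### 4.3 Proof of Proposition 5

*Step 1: comparison with $P$.* Apply Lemma 7 with $K_j=P$ and $\eta=C\Delta$. The best approximation to $p_j$ by a function of $X_v$ is $\mathrm{Law}(X_u\mid X_v)$, which is within $C\Delta$ of $P(X_v,\cdot)$. So for $j\ge2n$,
$$\|\delta_j\|\le\tfrac14\max_{0\le i<\ell}\|\delta_{j-i}\|+C(\Delta+\sqrt\sigma).$$
Taking $k=2n+\ell\lceil\log(1/s)\rceil$ gives
$$\|p_k-P(X_v,\cdot)\|\le C(\Delta+\sqrt\sigma).\tag{9}$$

*Step 2: the edge law.* Expose spins one at a time, moving outwards. By (9), the law of $X$ on any fixed finite subtree is within $O(\Delta+\sqrt\sigma)$ of $\mu$. Compare this with (5). It follows that $\sum_e\omega(x_e)$ has the same value, up to $O(\Delta+\sqrt\sigma)$, for any two valid fillings of a fixed set with the same boundary.

Fix a flexible configuration on some generation below a root. For each $a$, choose a valid extension with root spin $a$, and let $\psi(a)$ be the sum of $\omega$ over its edges. Join two such trees by an edge, or join $d$ identical ones to a central vertex. This shows that both
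$$\psi(a)+\omega(a,a')+\psi(a')\qquad\text{and}\qquad\omega(a,a')+\psi(a')$$
are constant over allowed pairs, up to $O(\Delta+\sqrt\sigma)$. Hence the same is true of $\psi$, and then of $\omega$.

The sum of $\rho-Q$ over allowed pairs is $-\tau$. Therefore
$$\Delta\le C(\Delta+\sqrt\sigma)/A+C\tau.$$
Fix $A$ so large that this forces $\Delta\le\sqrt\sigma$.

*Step 3: comparison with $\bar p_j$.* Let $K_j(e)(a,\cdot)$ be the law of $X_u$ given $X_v=a$, the spins in $T(e)\setminus T_j(e)$, and the event that $e$ is allowed. Replace this row by $P(a,\cdot)$ if it is undefined or not within $\varepsilon_0$ of $P(a,\cdot)$.

Lemma 6, with $\mathcal H=\mathcal O_j$, gives $\|K_j(X_v,\cdot)-\bar p_j\|\le C\sqrt\sigma$ for $j\ge n$. So Lemma 7 applies with $\eta=C\sqrt\sigma$. Since $\bar p_j$ is the best $\mathcal O_j$-measurable approximation to $p_j$,
$$\|p_j-\bar p_j\|\le\tfrac14\max_{0\le i<\ell}\|p_{j-i}-\bar p_{j-i}\|+C\sqrt\sigma\qquad(j\ge2n).$$
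For $j\le2n$, the left side is $O(\sqrt\sigma)$ by (5), because $\gamma_{T_j}$ is $\mathcal O_j$-measurable. Hence $\|p_j-\bar p_j\|^2\le C\sigma$ for all $j$.

*Step 4: entropy.* For $j\le2n$, condition also on the indicator of $\mathsf V$, with $B$ centred at $v$. This gives
$$I(X_u;\mathcal G_j\mid\mathcal O_j)\le\mathcal I+H(\mathbf 1_{\mathsf V})+\mathbb P(\mathsf V^c)\log|S|\le\sigma.$$

For $j>2n$, write this information as $\sum_y\mathbb E[p_j(y)\log p_j(y)-\bar p_j(y)\log\bar p_j(y)]$. Let $c$ be half the least nonzero entry of $P$. The events $\{\bar p_j(y)\ge c\}$ contribute at most $\|p_j-\bar p_j\|^2/c$. By Lemma 6,
$$\mathbb E[\bar p_j(y);\ \bar p_j(y)<c]\le\tau+\sigma.$$
So by Jensen's inequality the remaining contribution is $O(\sigma\log(1/\sigma))$.

The same argument, using (9), bounds $I(X_u;\mathcal G_k\mid X_v)$. Now (2) gives
$$N\le Ck\sigma\log(1/\sigma)=o(s).$$
Together with $\Delta^2\le\sigma$ and (4), this gives $\mathcal L=o(s)$. ∎

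## 5. Lowering the free energy with few changes

**Lemma 8.** Decrease $s_0$ if necessary. Let $s\le s_0$, and let $X$ be a block factor with $\mathcal L(X)\le s$ and $\tau(X)\le s^4$. Then there is an equivariant function $\tilde X$ of $X$ and fresh IID labels, whose law is that of a block factor, such that
$$\mathcal L(\tilde X)\le s/2,\qquad\tau(\tilde X)=\tau(X),\qquad\mathbb P(\tilde X_o\ne X_o)\le s^{1/5}.$$

*Proof.* We first describe one step $X\to X'$. In this proof $s$ is fixed, and $o(1)$ refers to $p\to0$, uniformly in $X$.

*The law of one step.* Let $U$ mark each vertex with probability $p$. A *centre* is a marked vertex with no other mark within distance $4n+4$. Let $t\sim p$ be the density of centres. A centre $v$ is *active* if $X$ is valid on $\overline{B_{2n}(v)}$.

Obtain $X'$ by resampling the blocks $B_{2n}(v)$ of active centres independently from $\gamma$. This preserves $\tau$ and the class of block factors.

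Let $Y$ record $U$, the active centres, and the spins outside active blocks. Let $\xi_v$ and $\xi'_v$ be the old and new contents of the block at an active centre $v$, and let them be constant at other vertices. By Lemma 2(b,c),
$$f(X')\ge f(X)+H(\xi'_o\mid Y)-H(\xi_o\mid Y).$$
By mass transport, the linear part of the change in $\langle\phi,\rho\rangle+A\Delta^2$ is the expected change of $-\log\gamma_B$ at an active centre $o$. Hence
$$\mathcal L(X')\le\mathcal L(X)-tJ+O(t^2),$$
where
$$J=\mathbb E\big[D(\mathrm{Law}(\xi_o\mid Y)\,\|\,\gamma_B)\,\mathbf 1_{\mathsf V}\ \big|\ o\text{ is a centre}\big].$$

We claim that $\mathcal I(X')\le J+o(1)$. By convexity, conditioning also on $U$ and the active centres can only increase $\mathcal I(X')$. With probability $1-o(1)$ there is no mark in $B_{4n+4}(o)$. On that event, $X'$ agrees with $X$ on $\bar B$, and the other blocks are as they would be if $o$ were a centre. Their new contents carry no further information about $X_B$.

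So this event contributes at most $J$, if the old kernel $\gamma_B$ is used. The new kernel differs from it by a factor $1+o(1)$, and all the divergences are bounded in terms of $n$ and $A$. This proves the claim, and therefore
$$\mathcal L(X')\le\mathcal L(X)-t\big(\mathcal I(X')-o(1)\big).\tag{10}$$

*Realising the step.* Give the centres independent uniform times. At an active centre $v$, take the conditional law of $\xi_v$ given $Y$, the times, and all $\xi_w$ with earlier times. Couple this law maximally with $\gamma$. Using fresh randomness, draw $\xi'_v$ from the coupling, given the actual value of $\xi_v$.

This rule is measurable and equivariant, since the conditional laws are limits of conditional laws in finite balls. It involves no recursion, because it reads only the old contents.

Given $Y$, the times, and all earlier old and new contents, $\xi'_v$ has law $\gamma$. Ordering any finite set of centres by time shows that the $\xi'_v$ are conditionally independent given $Y$. So $X'$ has the law described above.

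The conditioning used at $o$ is coarser than conditioning on $X_{B^c}$, $\mathsf V$ and independent labels. Convexity and Pinsker's inequality therefore give
$$\mathbb P(X'_o\ne X_o)\le t|B|\sqrt{\mathcal I(X)}.\tag{11}$$

*Iteration.* Fix a small $p$ and form $X^0=X,X^1,\dots$. Stop at the first $m\ge1$ with $\mathcal I(X^m)\le s^{3/2}$. By (10), for $1\le i<m$ the $i$th step lowers $\mathcal L$ by at least $t\mathcal I(X^i)/2$. By (4), $\mathcal L\ge-s$ throughout. So $m$ is finite,
$$\sum_{1\le i<m}t\,\mathcal I(X^i)\le4s,$$
and $\mathcal L(X^m)\le2s$. Proposition 5 gives $\mathcal L(X^m)\le s/2$. By (11),
$$\mathbb P(X^m_o\ne X_o)\le o(1)+|B|\,s^{-3/4}\cdot4s\le s^{1/5}.\qquad∎$$

## 6. Proof of Theorem 1

The dynamics leaves forbidden edges in place. The next lemma removes almost all of them.

**Lemma 9.** For every $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. If $X$ is a block factor with $N+\Delta^2\le\varepsilon'$, then for every $\tau_0>0$ there is a local function $X'$ of $X$ and marks with
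$$\mathbb P(X'_o\ne X_o)\le\varepsilon,\qquad\mathcal L(X')\le\varepsilon,\qquad\tau(X')\le\tau_0.$$

*Proof.* By (4) and Lemma 2(d), the second bound follows from the first with a smaller $\varepsilon$. It suffices to construct $X'$ as a factor of $X$ and IID labels, and then approximate it by a local function.

Take $r$ large. Let $R_0$ consist of the endpoints of all forbidden edges, and of all edges $e$ for which $X_{L_r(e)}$ is not flexible. If $\varepsilon'$ is small, Lemma 2(e) shows that its density $h_0$ is at most $C\exp(-e^{cr})$.

*Closing up.* Choose an FIID colouring of the paths of length at most $2r$, with finitely many colours, such that paths of one colour are disjoint. Cycle through the colours indefinitely. At each step, add to the current set every path of the current colour whose ends both lie in the set.

A path that adds vertices adds at most $2r$ of them, and adds strictly more edges than vertices. So Lemma 4 gives, for the current density $h$,
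$$h\le(2r+1)h_0+Crh/\log(1/h).$$
Thus $h\le e^{-C'r}$ implies $h\le6rh_0$. One step multiplies $h$ by at most $2r+1$, and $h_0$ is doubly exponentially small. So $h\le6rh_0$ at all steps.

The limit set $R$ contains every path of length at most $2r$ whose ends lie in $R$. For each edge $e$ leaving $R$, the set $T_{2r}(e)$ therefore misses $R$. By (★), the sets $T_r(e)$ for these edges are disjoint. Their last levels are flexible.

Consequently, for any new spins on $R$, we can change the spins in these sets $T_{r-1}(e)$ so that every edge not contained in $R$ is allowed. The density of changed vertices is at most $Crb^rh_0$, which is small for large $r$.

*Choosing spins on $R$.* Call a *piece* either a vertex of degree at most $1$, or a path of $i_0$ vertices of degree $2$. Repeatedly delete a maximal FIID family of disjoint, nonadjacent pieces. The limit set has no pieces, so it satisfies $h_1=0$ and $h\le Ch_3$. Its density is small, so (3) forces it to be empty.

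Stop when the remaining density is below $\tau_0/2$, and give the remaining vertices a fixed spin. Restore the pieces in reverse order, choosing valid spins at random. This is possible because $P^{i_0+1}$ is positive. Forbidden edges then occur only inside the remaining set. ∎

Call $P$ *approachable* if there are block factors for which $N+\Delta^2$ is arbitrarily small.

**$P$ is approachable.** For $0\le\lambda\le1$, put
$$P_\lambda(a,a')=\lambda P(a,a')+(1-\lambda)\pi(a').$$
Its second-eigenvalue modulus is $\lambda\theta$. The $P_\lambda$-chain consists of independent $P$-chains on the clusters of bond percolation with parameter $\lambda$. Its boundary spins can thus be simulated from those of the $P$-chain, so Lemma 1(a) holds uniformly in $\lambda$.

For $\lambda<1$, all pairs are allowed. Hence $A$ and $s_0$ can be chosen uniformly on compact subsets of $[0,1)$.

The set of $\lambda$ for which $P_\lambda$ is approachable is closed and contains $0$. Suppose it contains $\lambda_0<1$. By (4), a good enough block factor for $\lambda_0$ has free energy at most $s_0$ for all nearby $\lambda$. Iterating Lemma 8 shows that those $P_\lambda$ are approachable too. By connectedness, $P=P_1$ is approachable.

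**Taking the limit.** Put $s_i=2^{-i}s_0$, and let $\varepsilon'_i\le s_i$ be given by Lemma 9 for $\varepsilon=s_i$. Start with a block factor satisfying $N+\Delta^2\le\varepsilon'_0$.

Suppose the current process satisfies $N+\Delta^2\le\varepsilon'_i$. Choose $j\ge i$ with $s_j\le\varepsilon'_{i+1}$. Apply Lemma 9 with $\tau_0=s_j^4$, and then Lemma 8 with $s=s_i,s_{i+1},\dots,s_j$. By (4), the result satisfies $N+\Delta^2\le\varepsilon'_{i+1}$. In this round the spin at $o$ changes with probability at most $Cs_i^{1/5}$.

Use fresh labels at each step. All the processes are then factors of one IID field, and by Borel–Cantelli they converge almost surely. The limit is FIID, and its law is $\mu$ by Lemma 2(e).

Finally, suppose that $\mu$ is non-reconstructible and $b\theta^2=1$. The case just proved applies to each $P_\lambda$ with $\lambda<1$, and these chains converge weakly to $\mu$. ∎

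## 7. Finitely dependent processes

### Proof of Theorem 2

Give the tree edges of $T\times\mathbb Z$ at odd heights the sign $\chi=-1$, and give all other edges the sign $\chi=1$. Take independent uniform signs $\zeta_x$ at the vertices, and put
$$X_{xy}=\chi_{xy}\zeta_x\zeta_y.$$
The squares generate the cycle space. So $X$ is uniform among the edge signings whose product around every square is $-1$. It is therefore automorphism-invariant, and it is a Markov field. Edge sets with no common vertex are independent.

To obtain a finite-valued vertex process, take an independent invariant finitely dependent colouring in which vertices within distance $2$ get different colours. Such a colouring exists by Timár's theorem for bounded-degree graphs [23]. At each vertex, record its colour, together with the colours of its neighbours and the corresponding edge signs. This process is finitely dependent and has $X$ as a factor.

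It remains to show that $X$ is not FIID. The argument is an elementary instance of Popa's spectral-gap deformation method [16].

Suppose $X=X(U)$ for IID standard Gaussian labels $U$. Let $\mathsf S$ be the vertical shift, which is mixing. For $v\in T$, let $c_v(U)$ be the sign of the edge from $(v,0)$ to $(v,1)$. For an independent copy $U'$, put $U^t=U\cos t+U'\sin t$. If $t$ is small, $X(U)$ and $X(U^t)$ differ on any given edge with probability at most a prescribed $\varepsilon$.

Let $z_v^n$ be the product of $X_e(U)X_e(U^t)$ along the vertical path from $(v,0)$ to $(v,n)$. For $u\sim v$, the square relations show that $z^n_uz^n_v$ involves only two horizontal edges. Hence $\mathbb P(z_u^n\ne z_v^n)\le2\varepsilon$.

The process $(z_v^n)_v$ is FIID on $T$, so its correlation across an edge is at most $2\sqrt b/d<1$ [2]. Thus $1-(\mathbb Ez_v^n)^2\le C\varepsilon$. Also $z^0_v=1$ and $|\mathbb Ez_v^{n+1}-\mathbb Ez_v^n|\le2\varepsilon$. For small $\varepsilon$, it follows that $\mathbb Ez_v^n\ge1/2$ for all $n$.

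By the mean ergodic theorem, the unitary operator $g\mapsto z_v^1\,(g\circ\mathsf S)$ has a nonzero real fixed vector. Its modulus is constant by ergodicity. Therefore
$$c_v(U)\,c_v(U^t)=g\cdot(g\circ\mathsf S)$$
for some sign $g=g(U,U')$. Take $t=\pi/(2m)$ with $m$ large, and multiply $m$ rotated copies of this identity. We get the same identity for $c_v(U)c_v(U')$, with a new sign $g$.

This says that the nonzero Hilbert–Schmidt operator with kernel $g(U,U')$ commutes with the unitary operator $V_vk=c_v\,(k\circ\mathsf S)$. Hence $V_v$ has a finite-dimensional invariant subspace, and so an eigenfunction $k$, with eigenvalue $\lambda$. Again $|k|$ is constant. For a neighbour $u$ of $v$, equivariance gives an eigenfunction $k'$ of $V_u$ with the same eigenvalue.

Let $w$ be the sign of the edge from $(u,0)$ to $(v,0)$. The square relation reads $c_v\,(w\circ\mathsf S)=-c_uw$, so $V_v(wk')=-\lambda wk'$. Then $wk'/k$ is an eigenfunction of $\mathsf S$ with eigenvalue $-1$. This contradicts mixing. ∎

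### Proof of Theorem 3

Let $\nu$ be the law of the field. Choose $k\ge1$ so that $\nu$ is $k$-dependent and its conditional law on any finite set depends only on the spins within distance $k$.

Two independent samples can be *glued* at an edge $e$. Use one sample on each side, erase $W_k(e)$, and refill it from the conditional law. The two sides of $W_k(e)$ are independent under $\nu$, so the result has law $\nu$. The refilling reads only $W_{2k}(e)$.

Colour the edges greedily in IID random order, with finitely many colours, so that edges of one colour are more than $4k$ apart. This colouring is finitary. At stage $i$, each component of the forest of edges with colours at most $i$ will hold a configuration on the *whole* tree. Given the colouring, these configurations will be independent with law $\nu$.

At stage $0$, each vertex generates its own sample from private randomness. It does so spin by spin, along an enumeration of $T$ that orders each sphere around it by IID labels.

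At stage $i$, a new component is a union of old components joined by edges of colour $i$. Cutting $T$ at those edges gives one region for each old component. Use that component's configuration on its region, and glue at all the cut edges.

These gluings read disjoint sets. By induction, the construction for any finite connected family of old components gives a sample of $\nu$. On each finite set, the full construction agrees with that for a large enough family. So it too has law $\nu$, and different new components remain independent.

After the last colour there is one component, holding a sample of $\nu$. Each spin at each stage is determined by finitely many labels and finitely many spins of the previous stage. There are finitely many stages, so the coding is finitary. ∎
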